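\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\Xt}{\widetilde X}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Pin}{\operatorname{Pin}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Int}{\operatorname{int}}
\DeclareMathOperator*{\colim}{colim}
\def\co{\colon\thinspace}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
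\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[HMS for smooth torus fibrations]{Homological mirror symmetry for smooth torus fibrations is an equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed symplectic manifold fibred by smooth Lagrangian tori over a base $Q$, and let $Y$ be its rigid analytic mirror. Assuming that $\pi_2(Q)=0$, Abouzaid embedded the Fukaya category of tautologically unobstructed Lagrangians in the derived category of twisted coherent sheaves on $Y$. We prove that, once unions of Lagrangians are allowed to carry bounding cochains, the split-closed Fukaya category is equivalent to this derived category. No assumption is made on $Q$, and $Y$ need not be algebraic. In fact, every twisted coherent sheaf is a summand of a bounding cochain on finitely many Hamiltonian images of a single fibre. The main new ingredient is a characterisation of such summands, among complete modules over the Fukaya category, by a compactness property which is local on $Q$.
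\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the main result}

Let $\pi\co X\to Q$ be a Lagrangian torus fibration without singular fibres, on a closed connected symplectic manifold of dimension $2n$. Fix a field, and write $\Lambda$ for the Novikov field over it, $T$ for the Novikov variable, $R$ for the valuation ring, and $\fm$ for its maximal ideal. The integral affine structure of $Q$ determines a rigid analytic space $Y$ over $\Lambda$. The obstructions to choosing a Lagrangian section of $X$ and a $\Pin$ structure on $Q$ determine a gerbe $\beta$ on $Y$. We write $D^b(Y,\beta)$ for the derived category of $\beta$-twisted coherent sheaves; its definition is recalled in Section \ref{sec:mirror}.

Kontsevich and Soibelman \cite{KS} conjectured, in the presence of a Lagrangian section, that the Fukaya category of $X$ is equivalent to the derived category of $Y$. The strongest general result is due to Abouzaid \cite{A17,A21}: if $\pi_2(Q)=0$, then family Floer cohomology embeds the Fukaya category of graded, tautologically unobstructed Lagrangians fully faithfully in $D^b(Y,\beta)$. This does not determine which sheaves arise. Equivalences are known for elliptic curves and their powers \cite{PZ,AS}, where the mirror category is generated by powers of an ample line bundle, and these come from Lagrangian sections. No such generators are available when $Y$ is not algebraic or $\beta$ is not torsion, and the full statement is described in \cite{ACHRW} as an expectation even for tori.

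We shall prove an equivalence for every $X$. Gradings of Lagrangians are taken with respect to the vertical distribution.

\begin{defin}\label{def:brane}
A \emph{brane} is a non-empty closed embedded graded Lagrangian $L\subset X$, equipped with a $\Pin$ structure, a local system of free $R$-modules of finite positive rank, and a path $\{J_L^\nu\}_{\nu\geq1}$ of tame almost complex structures. We require that every $J_L^\nu$-holomorphic disc with boundary on $L$, and every $J^\nu_L$-holomorphic sphere meeting $L$, be constant if its area is at most $\nu$.
\end{defin}

The Lagrangians of \cite{A21} are branes, with a constant path. We show in Lemma \ref{lem:adiabatic} that the fibres $X_q$ are always branes.

Classical transversality methods produce a dg category $\cA$ over $R$ whose objects are the branes (Proposition \ref{prop:floer}). We define an object of the \emph{Fukaya category} $\cF(X)$ to be a pair $(K,b)$, where
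\begin{equation}\label{eq:MC}
K=\bigoplus_{i=1}^m K_i[d_i],\qquad b\in\fm\cdot\cA^1(K,K),\qquad db+b^2=0 .
\end{equation}
The morphisms are the complexes $\cA(K,K')\otimes_R\Lambda$, with differential twisted by $b$ and $b'$. For transverse $K_i$, the element $b$ is a bounding cochain on the immersed Lagrangian $\bigcup K_i$, as in \cite{FOOO,AJ}. The only difference with a twisted complex is that $b$ need not be triangular. We write $\cF(X)^\pi$ for the split closure.

\begin{thm}\label{thm:main}
For every Lagrangian torus fibration without singular fibres on a closed connected symplectic manifold, there is a quasi-equivalence
\begin{equation}
\cF(X)^\pi\simeq D^b(Y,\beta).
\end{equation}
Moreover, if $S$ is any brane, for instance a fibre, then every object is a summand of a pair $(K,b)$ in which all the $K_i$ are Hamiltonian images of $S$.
\end{thm}

Restricting to objects with $b=0$ recovers the existence of Abouzaid's embedding, without its topological hypothesis:

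\begin{cor}
The Fukaya category of branes embeds fully faithfully in $D^b(Y,\beta)$, whether or not $\pi_2(Q)$ vanishes. \qed
\end{cor}

No example with $\pi_2(Q)\neq0$ is known, so the principal content of Theorem \ref{thm:main} is essential surjectivity.

\begin{rem}
The equivalence is a family Floer functor. By Lemma \ref{lem:stalk}, the dual of the complex mirror to $L$ restricts, over $q\in Q$, to the Floer complex of $L$ with the fibre $X_q$ carrying its completed universal local system, as in \cite{A21}. Our proof does not use the theorem of \cite{A21}, and we do not compare the two functors at the chain level.
\end{rem}

\begin{rem}
We do not treat singular fibres, ungraded Lagrangians, or Lagrangians whose Floer theory requires virtual fundamental chains. We also do not decide whether the branes split-generate $\cF(X)$ in the usual sense, that is, using only triangular $b$.
\end{rem}

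\subsection{A summary of the proof}

We work in a category $\cC$ of complete $\cA$-modules, neglecting those annihilated by $\fm$, as in \cite{Fuk,Kuw}. Wrapping by functions on $Q$ defines, for each closed set $P\subset Q$, a localisation $M\mapsto M_P$, and these satisfy a Mayer--Vietoris property. This is a module version of Varolgunes's construction \cite{Var}, and of the Fukaya categories with supports of Abouzaid, Groman, and Varolgunes \cite{AGV}. Their descent theorem concerns morphisms between global Lagrangians, whereas we must also glue objects.

The first step is local. A local section, bent at its boundary so as to become vertical, defines a module $\Pi$. Modulo a small power of $T$, a brane transverse to $X_q$ splits near $q$ into its sheets, and each sheet is a copy of $\Pi$. We deduce that the endomorphism ring of $\Pi_P$ is the affinoid ring of $P$. Only curves of arbitrarily small energy have to be examined, because a map of complete complexes is invertible as soon as it is so modulo $T^\epsilon$; the same principle is used in \cite{Tam}. Gluing identifies $D^b(Y,\beta)$ with the category of modules which are locally perfect over $\Pi$.

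The second step produces Lagrangians from such a module $M$. Each localisation of $M$ is compact up to a bounded power of $T$. By Mayer--Vietoris, so is $M$. There is therefore a constant $\delta$, \emph{independent of $a$}, such that multiplication by $T^\delta$ on the cone of $T^a\co M\to M$ factors through a finite twisted complex of branes. Approximations of this kind, for Lagrangians by cotangent fibres, appear in \cite{ABC,GVZ}. Our observation is that the approximation can be made exact. The cone of $T^a$ is deformed into $M\oplus M[1]$ by a Maurer--Cartan element of valuation $a$. If $a>\delta$, the homological perturbation lemma transfers this element to a bounding cochain on the finite complex, of which $M$ is then a summand.

Finally, the condition on $\pi_2(Q)$ is avoided by collapsing the fibres, as in the adiabatic limit of \cite{KS}. This pushes the area of all discs to infinity. A different approach to the unobstructedness of torus fibres is due to Solomon \cite{Sol}.

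\subsection{Outline of the paper}

Section \ref{sec:floer} contains the perturbation argument and states the input from Floer theory. Section \ref{sec:loc} constructs the localisations, and Section \ref{sec:local} computes them. Theorem \ref{thm:main} is proved in Section \ref{sec:global}. The construction of $\cA$ is given in Appendix \ref{sec:construction}.

\section{Floer theory over the Novikov ring}\label{sec:floer}

\subsection{Complete modules and bounding cochains}

Statements about $R$-modules will be understood modulo modules annihilated by $\fm$, as in almost ring theory \cite{GR}. This applies to vanishing, exactness, invertibility, and equality of morphisms. Since $\fm$ has projective dimension $1$, a compatible family of classes $T^\eta u$, for $\eta>0$, determines a morphism $u$ in this sense. We write $M/T^a$ for the cone of $T^a$. A morphism $u$ is an \emph{$\eta$-isomorphism} if there is a morphism $v$ with $uv=T^\eta$ and $vu=T^\eta$.

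Let $\cB$ be a small dg category over $R$ whose morphism complexes are torsion free and $T$-adically complete. Let $\cC(\cB)$ be the quotient of the derived $\infty$-category of right $\cB$-modules by the modules $M$ for which the cohomology of $M/T$ is annihilated by $\fm$. This is a presentable stable category, whose morphism complexes are computed by completing the target. We put
\begin{equation}
[M,N]_a=H^*\big(\Hom(M,N)/T^a\big),\qquad a>0 .
\end{equation}
The vanishing of this group does not depend on $a$, and $N$ vanishes if and only if $[K,N]_a=0$ for all objects $K$ of $\cB$. In particular, a morphism which is invertible modulo some $T^a$ is invertible. Applying this to $1-T^{a-\eta}u$ shows that
\begin{equation}\label{eq:divisible}
\text{if $T^\eta\id_N=T^au$ with $\eta<a$, then $T^\eta\id_N=0$.}
\end{equation}
We call $M$ \emph{small} if $[M,-]_a$ commutes with filtered colimits. Objects of $\cB$ are small.

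Let $\cC(\cB)_\Lambda$ be obtained by tensoring morphisms with $\Lambda$ and adding summands. A pair $(K,b)$ as in Equation \eqref{eq:MC} defines a module which agrees with $K$ modulo a small power of $T$. Reducing modulo this power shows that morphisms from $(K,b)$ are computed by the twisted differential. Such pairs therefore form a full subcategory of $\cC(\cB)_\Lambda$. Rescaling the summands by powers of $T$ shows that this subcategory is closed under cones, and contains every deformation of a finite twisted complex by an element of positive valuation.

\begin{lem}\label{lem:perturb}
Let $M\in\cC(\cB)$. Suppose that $\delta<a$, and that $T^\delta\id_{M/T^a}$ factors through a finite twisted complex $E$. Then $M$ is a summand, in $\cC(\cB)_\Lambda$, of a pair $(K,b)$ with the same terms as $E$.
\end{lem}
\begin{proof}
Represent $M$ by the completion of a semi-free dg module, and let $N$ be the mapping cone of $T^a$. The complexes of dg module maps among $N$ and $E$ are complete and torsion free, and compute morphisms in $\cC(\cB)$. Write $D$ for the differentials of both modules. After increasing $\delta$ slightly and inverting $T$, we obtain chain maps $u\co N\to E$ and $v\co E\to N$, and a homotopy $w$, such that
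\begin{equation}
vu=1+Dw+wD,
\end{equation}
and such that $u$, $T^\delta v$, and $T^\delta w$ are defined over $R$.

Let $c$ be the negative of the connecting map of the cone. It is divisible by $T^a$, and $(N,D+c)=M\oplus M[1]$. Since $\delta<a$, the series $\alpha=(1-cw)^{-1}c=c(1-wc)^{-1}$ converges, and is divisible by $T^a$. We have
\begin{equation}
(1-cw)\big(D\alpha+\alpha D+\alpha vu\alpha\big)(1-wc)=Dc+cD+c^2=0 .
\end{equation}
Hence $b=u\alpha v$ satisfies $(D+b)^2=0$, and it is divisible by $T^{a-\delta}$. The same identity gives the usual formulae of the perturbation lemma \cite{Cr}: $u'=u(1+\alpha w)$ and $v'=(1+w\alpha)v$ are chain maps between $(N,D+c)$ and $(E,D+b)$, and $w+w\alpha w$ is a homotopy between $v'u'$ and the identity. By Yoneda's lemma, $b$ is a matrix of morphisms of $\cB$.
\end{proof}

\subsection{Lagrangian planes}

Fix a Riemannian metric on $Q$, and a number $r$ with $3r$ smaller than the injectivity radius. A \emph{chart} consists of an open set $U$ lying in a ball of radius $r$, integral affine coordinates $x$ in which $U$ is convex, a Lagrangian section over $U$, and a $\Pin$ structure on $TQ|_U$. It identifies $\pi^{-1}U$ with $U\times\bR^n/\bZ^n$, with coordinates $(x,p)$. For $f\in C^\infty(Q)$, we write $L(f)$ for the image of $L$ under the time-$1$ flow of $f\circ\pi$. Signs are chosen so that this map is $(x,p)\mapsto(x,p+df)$.

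Let $\cH$ be the convex set of smooth functions $h\co\bR^n\to\bR$ whose gradient takes values in a compact subset of $U$, and whose higher derivatives are bounded. Each defines a Lagrangian immersion
\begin{equation}
\Pi_h\co\bR^n\to X,\qquad p\mapsto(\nabla h(p),p).
\end{equation}
Deforming $h$ to a linear function equips $\Pi_h$ with a grading and a $\Pin$ structure. A path $\Pi_{h_t}(f_t)$ is generated by the Hamiltonian $\dot f_t\circ\pi-\dot h_t$. Curves with boundary on such an immersion are always required to lift to $\bR^n$ along the boundary.

A \emph{plane} is an immersion $\Pi_h(f)$, for some chart, with $h=\sum\chi_i(p_i)$ and each $\chi_i$ affine on both components of the complement of a compact interval. A plane is a union of lattice translates of finitely many compact pieces, so a generic Hamiltonian perturbation of a brane is uniformly transverse to it. There are two important cases:
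\begin{itemize}
\item The function $h_q(p)=\langle q,p\rangle$ defines the universal cover $\Xt_q$ of a fibre.
\item We call $\Pi_h$ a \emph{cap} if each $\chi_i''$ is positive on a bounded open interval and vanishes elsewhere. The image of $\nabla h$ is then a closed box $B$. The Legendre transform $h^*$ is continuous on $B$, and over $\Int B$ the cap is the graph of $dh^*$.
\end{itemize}

Let $\cJ_\epsilon$ be the space of compatible almost complex structures satisfying $|\pi_*v|^2\leq\epsilon\,\omega(v,Jv)$ for all $v$. A compatible $J$ amounts to a Lagrangian complement of the vertical distribution together with a metric on $\pi^*TQ$, and the inequality is a lower bound on this metric. Thus $\cJ_\epsilon$ is non-empty, contractible, and preserved by the flows of functions on $Q$.

\begin{lem}\label{lem:adiabatic}
There is a constant $c>0$ with the following property. For $J\in\cJ_\epsilon$, every $J$-holomorphic sphere, and every $J$-holomorphic half-plane with boundary on some $\Pi_h(f)$, is constant if its area is at most $c/\epsilon$. In particular, a path $J^\nu\in\cJ_{c/\nu}$ makes each fibre into a brane.
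\end{lem}
\begin{proof}
We may assume that $f=0$. The projection to $Q$ of such a curve has area at most $c$. A sphere in $Q$ of sufficiently small area is null-homotopic. Indeed, by the deformation theorem \cite{FF}, applied to a lifted triangulation, it is null-homologous in the universal cover, and Hurewicz's theorem applies. Next, the ball of radius $2r$ about any point can be collapsed by a uniformly Lipschitz map supported in the ball $V$ of radius $3r$. Hence a disc of sufficiently small area, with boundary in the smaller ball, is homotopic relative to its boundary into $V$. This determines $c$.

A holomorphic sphere as in the statement is now homotopic into a fibre, and has zero area. A half-plane of finite energy is exhausted by half-discs whose semicircular sides have length tending to $0$. Each of these is homotopic relative to its boundary into $\pi^{-1}V$, and the resulting map lifts to $T^*V$. There $\Pi_h$ is a simply connected Lagrangian, embedded as a Lipschitz graph. By Stokes's theorem, the area of the half-disc is bounded by a constant multiple of the square of the length of its semicircular side. The half-plane therefore has zero area.
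\end{proof}

We equip all planes with such a path $J^\nu$.

\subsection{The category and its continuation maps}

An \emph{isotopy} will mean either a Hamiltonian isotopy of a brane, or a path $\Pi_{h_t}(f_t)$ between planes, with uniform bounds on the derivatives of $\nabla h_t$. The generating Hamiltonian is part of the data, and the isotopy is \emph{monotone} if it is non-negative. A homotopy of isotopies is a two-parameter family of the same kind, with fixed ends, whose Hamiltonians form a flat connection. The following result is proved in Appendix \ref{sec:construction}.

\begin{prop}\label{prop:floer}
There is a dg category $\cA$ over $R$, with complete torsion-free morphism complexes, whose objects are the branes, and every plane defines an object of $\cC=\cC(\cA)$. For $K$ a brane and $L$ a brane or a plane, the following hold.
\begin{enumerate}
\item[(F1)] The group $[K,L]_a$ is the colimit, over non-degenerate Hamiltonians $H<0$, of the cohomology of the Floer complexes $CF^*(K,L;H)$ with coefficients in $R/T^a$. This identification respects products. If $K$ and $L$ are transverse, one may use $H=0$.
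\item[(F2)] A monotone isotopy from $L$ to $L'$ defines a morphism $L\to L'$, which induces the continuation map. It is invariant under homotopies through monotone isotopies, and concatenation corresponds to composition. The constant isotopy with constant Hamiltonian $\lambda$ defines $T^\lambda$.
\item[(F3)] There are isomorphisms $[K(g),L(f)]_a\cong[K,L(f-g)]_a$, compatible with the continuation maps for increasing $f$ and $g$.
\end{enumerate}
\end{prop}

In particular, we have compatible morphisms $L(f)\to L(g)$ for $f\leq g$. Also, a brane $K$ is $\eta$-isomorphic to its image under a Hamiltonian of oscillation at most $\eta$, compatibly with the morphisms $K(f)\to K(g)$. Consequently, to check that $[K,N]_a$ vanishes, or that $[K(g),N]_a\to[K(f),N]_a$ is invertible, for all $K$, it suffices to treat \emph{generic} $K$, meaning that $K$, $K(f)$, and $K(g)$ are transverse to the Lagrangians under discussion.

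If $\Pi_h$ and $\Pi_{h'}$ are planes and $h-h'$ is bounded below, we define a morphism in $\cC_\Lambda$
\begin{equation}\label{eq:kappa}
\kappa\co\Pi_h\to\Pi_{h'}
\end{equation}
as $T^{-\lambda}$ times the morphism of a monotone path in $\cH$ from $h+\lambda$ to $h'$, for large $\lambda$. Since $\cH$ is convex, it is independent of choices and compatible with composition.

\subsection{Curves of small energy}

If $K$ is transverse to $L$, the Floer differential vanishes modulo $T^\epsilon$ for small $\epsilon$. The group $[K,L]_\epsilon$ is then a direct sum indexed by intersection points. We call a map between such groups \emph{local} if it only connects summands lying over the same point of $X$.

\begin{lem}\label{lem:low}
Let $K$ be transverse to $L$ and $L'$. For sufficiently small $\epsilon$, the following hold modulo $T^\epsilon$.
\begin{enumerate}
\item The continuation map of a monotone isotopy from $L$ to $L'$ only connects an intersection point to itself. It vanishes at points where the Hamiltonian is positive at some time, and is the identity at points near which the Hamiltonian always vanishes. The same is true for isotopies of $K$.
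\item If $L$ is a brane, composition with any class in $[L,L']_a$ is local. The curves contributing to its value at $y\in K\cap L$ lie in an arbitrarily small neighbourhood of the component of $L\cap L'$ containing $y$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider a sequence of contributing curves whose topological energy tends to $0$. In the second case, we also let the Hamiltonian perturbation of the pair $(L,L')$ tend to $0$. The geometric energies tend to $0$, so by the mean value inequality the derivatives tend to $0$ uniformly. After lattice translations in the case of planes, a subsequence converges on compact sets to a constant. Along an end labelled by a transverse pair, the curves stay near a single intersection point, which must be this constant. This proves locality.

In the first case, the topological energy is the sum of the geometric energy and the boundary integral of the Hamiltonian, so the Hamiltonian vanishes at the limit point. Where it vanishes on a neighbourhood, the equation is translation invariant, and the constant strip is the only rigid solution. In the second case, the curves stay near $L\cap L'$ along the third end, hence near a single component.
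\end{proof}

\section{Localisation over the base}\label{sec:loc}

\subsection{The localisation functors}

For a brane $K$ and a function $f\geq0$ on $Q$, we call the cone of $K\to K(f)$ an \emph{elementary cone}, and refer to the support of $f$ as its support. Given a closed set $Z\subset Q$, a module $M$ is \emph{$Z$-local} if $[W,M]_a=0$ for all elementary cones $W$ supported away from $Z$. Elementary cones are small, so the category $\cC^Z$ of $Z$-local modules is closed under colimits, as well as limits. Its inclusion has a left adjoint $M\mapsto M_Z$. The fibre of $M\to M_Z$ is generated under colimits and shifts by the elementary cones supported away from $Z$. We write $M_q$ for $M_{\{q\}}$.

\begin{lem}\label{lem:formula}
For each brane $K$ there is a natural isomorphism
\begin{equation}\label{eq:formula}
[K,M_Z]_a\cong\colim_{f\in C_c^\infty(Q\setminus Z)}[K(-f),M]_a .
\end{equation}
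Moreover, $M_\emptyset=0$ and $(M_Z)_{Z'}=M_{Z\cap Z'}$, and $M_Z=\colim M_{Z_j}$ if $Z$ is the intersection of a decreasing sequence $Z_j$.
\end{lem}
\begin{proof}
The right hand side of Equation \eqref{eq:formula} is a cohomological functor of $M$ which commutes with direct sums. It agrees with $[K,M]_a$ if $M$ is $Z$-local. By (F3), it vanishes on the cone of $L\to L(g)$ if $g$ is supported away from $Z$, since adding $g$ preserves the indexing set. This proves Equation \eqref{eq:formula}.

For $Z=\emptyset$ the indexing set contains the constants, and $T^a$ acts by zero. The other two statements follow from the formula, because $C_c^\infty(U)+C_c^\infty(U')=C_c^\infty(U\cup U')$, and because $C^\infty_c$ commutes with increasing unions.
\end{proof}

Let $L$ be a brane or a plane. By (F3) and Equation \eqref{eq:formula}, the map $L(f)_Z\to L(g)_Z$ is invertible if $f\leq g$ and $f=g$ near $Z$. If $f<g$ on $Z$, choose a function $g'\geq\max(f,g)$ which agrees with $g$ near $Z$. Composing through $L(g')_Z$ defines a morphism
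\begin{equation}\label{eq:restricted}
L(f)_Z\to L(g)_Z .
\end{equation}
Using $f-\eta$ for all $\eta>0$, we extend this definition to the case $f\leq g$ on $Z$. These morphisms are compatible with composition. Hence the morphism \eqref{eq:restricted} is an $\eta$-isomorphism if $0\leq g-f\leq\eta$ on $Z$, and is invertible if $f=g$ on $Z$.

If $f_j$ is a cofinal sequence in $C^\infty_c(Q\setminus Z)$, then $\colim L(f_j)$ is $Z$-local by (F3), so it is $L_Z$. Therefore the morphisms \eqref{eq:restricted} induce an isomorphism
\begin{equation}\label{eq:wrap}
\colim_{f|_Z<0}\,[K,L(f)]_a\cong[K,L_Z]_a .
\end{equation}

\subsection{The Mayer--Vietoris property}

\begin{lem}\label{lem:excision}
Let $L$ and $L'$ be finite sums of shifts of branes and planes, let $u\in[L,L']_\epsilon$ have degree $0$, and let $U\subset Q$ be open. Suppose that, for generic $K$ and modulo a sufficiently small power of $T$, composition with $u$ is local and is invertible on the summands lying over $U$. Then the cone $N$ of $u\co L/T^\epsilon\to L'/T^\epsilon$ is $(Q\setminus U)$-local. In particular $N_P=0$ for compact $P\subset U$.
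\end{lem}
\begin{proof}
Let $W$ be the cone of $K\to K(f)$, with $f$ supported in $U$ and $K$ generic. The complex $\Hom(W,N)$ is linear over $R/T^\epsilon$, so it suffices to prove that its reduction to $R/T^{\epsilon'}$ is acyclic for some $\epsilon'=\epsilon/m$. This reduction is the total complex of a square whose cohomology is
\begin{equation}
\begin{array}{ccc}
[K(f),L]_{\epsilon'}&\longrightarrow&[K,L]_{\epsilon'}\\
\downarrow&&\downarrow\\
{[K(f),L']_{\epsilon'}}&\longrightarrow&[K,L']_{\epsilon'}.
\end{array}
\end{equation}
For small $\epsilon'$, all four maps are local, so the square is a direct sum over the points of $X$. Over $U$ both vertical maps are invertible. Away from the support of $f$ both horizontal maps are invertible, by Lemma \ref{lem:low}. The associated three-term sequence is therefore short exact, and the total complex is acyclic. The last statement follows from $N_P=(N_{Q\setminus U})_P=N_\emptyset$.
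\end{proof}

Applied to continuation maps, this shows that an elementary cone with support $A$ is $A$-local.

\begin{prop}\label{prop:MV}
For closed sets $Z$ and $Z'$, the natural map
\begin{equation}
M_{Z\cup Z'}\to M_Z\times_{M_{Z\cap Z'}}M_{Z'}
\end{equation}
is an isomorphism.
\end{prop}
\begin{proof}
Let $N$ be the fibre of $M\to M_{Z'}$. The claim is that $N_{Z\cup Z'}\to N_Z$ is invertible, that is, that $N_{Z\cup Z'}$ is $Z$-local. It suffices to prove this when $N$ is an elementary cone supported away from $Z'$.

Let $W$ be an elementary cone whose support $A$ is disjoint from $Z$. The support of $N$ is covered by the complements of $Z\cup Z'$ and of $A$. By a partition of unity, $N$ is an extension of an elementary cone supported away from $Z\cup Z'$, and of an elementary cone $N'$ whose support $A'$ is disjoint from $A$. The first is killed by localisation at $Z\cup Z'$. The second is $A'$-local, so $N'_{Z\cup Z'}=N'_{A'\cap(Z\cup Z')}$ is also $A'$-local, and $[W,N'_{Z\cup Z'}]_a=0$.
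\end{proof}

Let $\{P_i\}_{i\in I}$ be a finite closed cover of a closed set $P$, and write $P_\sigma=\bigcap_{i\in\sigma}P_i$. By Proposition \ref{prop:MV}, a $P$-local module vanishes if its localisations at all the $P_i$ do. Apply this to the total fibre of the cube $\sigma\mapsto M_{P_\sigma}$, with $P_\emptyset=P$, which becomes degenerate after localising at any $P_i$. We obtain
\begin{equation}\label{eq:cech}
M_P\cong\lim_{\emptyset\neq\sigma\subseteq I}M_{P_\sigma}.
\end{equation}

\subsection{Reduction to points}

By a \emph{polytope} we mean a compact subset of a chart defined by finitely many affine inequalities with integral slopes. It may have empty interior.

\begin{lem}\label{lem:slice}
Let $\rho\co A\to E$ be a natural transformation between contravariant functors from the subpolytopes of a given polytope to graded $R$-modules. Assume that both functors take decreasing intersections to colimits. Assume also that each cut $P=P_-\cup P_+$ along a hyperplane $x_k=t$ has a long exact Mayer--Vietoris sequence for $E$, and a short exact one for $A$. If $\rho$ is invertible on points, then it is invertible.
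\end{lem}
\begin{proof}
We argue by induction on the number of coordinates which are not constant on $P$, and let $x_k$ be one of them. Then $\rho$ is invertible on each slice $P_0=P\cap\{x_k=t\}$. Since $A(P_-)\oplus A(P_+)\to A(P_0)$ is surjective, so is the corresponding map for $E$, and the sequence for $E$ is short exact. By the snake lemma, if $C$ denotes the kernel or the cokernel of $\rho$, then $C(P)\cong C(P_-)\oplus C(P_+)$.

Take $y\in C(P)$ and $\eta>0$. By continuity, $T^\eta y$ vanishes on a slab around each slice. By compactness, it vanishes on each slab of a sufficiently fine subdivision. Hence $T^{2\eta}y=0$.
\end{proof}

\section{Local computations}\label{sec:local}

Throughout this section, $\Pi=\Pi_h$ is a cap with box $B$.

\subsection{Splitting a brane into sheets}

Let $K$ be a brane which is transverse to $X_q$, with $q\in\Int B$. Near $q$, it is a disjoint union of sections. Each of these agrees, as a graded Lagrangian with $\Pin$ structure, with $\Pi(g_i)[d_i]$ for a function $g_i\in C^\infty(Q)$ vanishing at $q$. We repeat each sheet according to the rank of the local system.

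\begin{prop}\label{prop:sheets}
There is a neighbourhood $D$ of $q$ such that, for all compact $P\subset D$ and all sufficiently small $\epsilon$,
\begin{equation}
K_P/T^\epsilon\cong\bigoplus_i\Pi(g_i)_P[d_i]/T^\epsilon .
\end{equation}
\end{prop}
\begin{proof}
Choose concentric closed balls about $q$, one strictly inside the other, over which this description of $K$ holds. Let $D$ be the interior of the smaller one. Choose $g\geq0$, vanishing exactly on $\overline D$, such that $dg$ is small and nowhere zero on the rest of the larger ball. Let $V_i$ be the part of the $i$th sheet lying over $\overline D$, and put $L_i=\Pi(g_i+g)[d_i]$. Then $V_i$ is an isolated component of both $K\cap K(g)$ and $K\cap L_i$, and $K(g)$ agrees with $L_i$ near $V_i$.

As in the proof of Lemma \ref{lem:low}, strips of small energy cannot leave a neighbourhood of an isolated component, uniformly as the Hamiltonian perturbation tends to $0$. For small $\epsilon$, the chords near $V_i$ therefore span a direct summand of the Floer complex of $(K,K(g))$ modulo $T^\epsilon$, and the same summand occurs in the Floer complex of $(K,L_i)$. Here we use the same almost complex structures for both pairs, which is legitimate since no bubbling occurs at small energy along a compact family of them. Let $c\in[K,K(g)]_\epsilon$ be the continuation class. Its component in this summand defines a class $c_i\in[K,L_i]_\epsilon$.

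Let $K'$ be generic, and let $y\in K'\cap V_i$ lie over $D$. By the second part of Lemma \ref{lem:low}, the triangles of small energy which compute $c\circ y$ and $c_i\circ y$ lie near $V_i$, and hence are the same. By the first part, $c\circ y=y$. The sheets are disjoint and composition with each $c_i$ is local, so the class $(c_i)\in[K,\bigoplus L_i]_\epsilon$ satisfies the hypothesis of Lemma \ref{lem:excision} over $D$. Since $g$ vanishes on $D$, the result follows.
\end{proof}

\begin{cor}\label{cor:small}
For each compact $P\subset\Int B$, the object $\Pi_P$ is small in $\cC^P$.
\end{cor}
\begin{proof}
Given $q\in P$, choose a Hamiltonian image $K$ of a fibre which meets $X_q$ transversely and non-trivially. Replacing $K$ by $K(-g_1)$, we may assume that $g_1=0$. For $P'$ near $q$, a shift of $\Pi_{P'}/T^\epsilon$ is then a summand of $K_{P'}/T^\epsilon$. Thus $\Pi_{P'}$ is small in $\cC^{P'}$. Localisation preserves colimits, so Equation \eqref{eq:cech} for a fine cover of $P$ gives the result.
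\end{proof}

\begin{cor}\label{cor:generate}
Let $S$ be a brane. Every object of $\cC$ is a filtered colimit of finite twisted complexes of Hamiltonian images of $S$.
\end{cor}
\begin{proof}
We first show that $N=0$ if $[\phi S,N]_a=0$ for all Hamiltonian diffeomorphisms $\phi$. By Equation \eqref{eq:formula}, $[\phi S,N_q]_a=0$ for all $q$ and $\phi$. Choose a cap over $q$, and choose $\phi$ so that $\phi S$ meets $X_q$ transversely and non-trivially. Since $\Pi(g_i)_q\cong\Pi_q$, Proposition \ref{prop:sheets} gives $[\Pi_q,N_q]_a=0$. The same proposition then gives $[K,N_q]_a=0$ for generic $K$, so $N_q=0$. Lemma \ref{lem:slice}, with $A=0$ and $E(P)=[K,N_P]_a$, shows that $N_P=0$ for all polytopes. Equation \eqref{eq:cech} gives $N=0$.

Given any module, restrict it to the full subcategory on the objects $\phi S$, and choose a semi-free resolution. The cone of the resulting evaluation map is orthogonal to all $\phi S$, so it vanishes. A semi-free module is a filtered union of finite ones.
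\end{proof}

\subsection{The stalk of a cap}

The module $\Xt_q$ is $\{q\}$-local by (F3). Since $h\geq h_q-h^*(q)$, the linear path between these functions defines a morphism $\Pi\to\Xt_q$ in $\cC$.

\begin{lem}\label{lem:stalk}
For $q\in\Int B$, the induced morphism $\Pi_q\to\Xt_q$ is an isomorphism.
\end{lem}
\begin{proof}
We may assume that $q=0$ and $h^*(0)=0$. Choose convex functions $\chi_{i,1}$ with zero set $[-1,1]$, which are affine near $\pm\infty$ with the same slopes as $\chi_i$. Let $\chi_{i,j}$ be obtained by stretching the zero set to $[-j,j]$ and translating the two remaining parts. Put $h_j=\sum_i\chi_{i,j}(p_i)$, so that $h_j^*=h_1^*+(j-1)\sum|x_i|$ on $B$.

The sequences $h^*+k|x|^2-1/k$ and $h_j^*-1/j$ are both cofinal among the continuous functions on $B$ which are negative at $0$. The Legendre transforms of all these functions lie in $\cH$, because $|x|^2$ is convex. By (F2), the two sequences of planes have the same colimit of Floer groups, compatibly with the maps to $\Xt_0$. By Equation \eqref{eq:wrap}, the first colimit is $[K,\Pi_0]_\epsilon$. The constants $1/j$ only change the second by a module annihilated by $\fm$. It remains to show, for generic $K$ and some $\epsilon$, that
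\begin{equation}
\colim_j\,[K,\Pi_{h_j}]_\epsilon\to[K,\Xt_0]_\epsilon
\end{equation}
is invertible.

Lemma \ref{lem:low} applies to the isotopies from $h_j$ to $h_{j+1}$ and to $0$. Its constant is uniform in $j$, since the planes, and the isotopies near the zero sets of their Hamiltonians, have only finitely many local models up to lattice translation. These zero sets are the cubes $[-j,j]^n$, over which $\Pi_{h_j}$ agrees with $\Xt_0$. The maps therefore kill the generators outside the cube, fix those in its interior, and send those on its boundary to the interior of the next cube. The colimit is thus spanned freely by the intersection points of $K$ with $\Xt_0$.
\end{proof}

\subsection{Affinoid rings}\label{sec:affinoid}

For an affine function $\xi=\lambda+\langle\alpha,x\rangle$ with $\alpha\in\bZ^n$, we write $e^\xi=T^\lambda z^\alpha$. Given a polytope $P$, let $A(P)$ be the $R$-span of the monomials with $\xi\geq0$ on $P$, and let $\Gamma^P_0$ be its $T$-adic completion. Then $\Gamma^P=\Gamma_0^P\otimes_R\Lambda$ is the ring of functions on the affinoid domain of $Y$ lying over $P$. Restriction to any non-empty subpolytope is injective on $\Gamma^P$.

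Extend $\xi$ from a neighbourhood of $B$ to a smooth function on $Q$. Translation by $\alpha$ acts trivially on $X$, so $\Pi(\xi)$ is the same immersion as $\Pi$. For $P\subset\Int B$, the morphism \eqref{eq:restricted} therefore defines
\begin{equation}
\rho_P(e^\xi)\co\Pi_P\to\Pi(\xi)_P=\Pi_P .
\end{equation}
By (F2), this gives a ring homomorphism $\rho_P\co A(P)\to H^0\End(\Pi_P)$, compatible with restriction.

The same construction applies to $\Xt_q$, and commutes with the isomorphism of Lemma \ref{lem:stalk}. The isotopy $\Xt_q(t\xi)$ is a reparametrisation with constant Hamiltonian $\xi(q)$. Hence
\begin{equation}\label{eq:deck}
\text{$\rho_q(e^\xi)$ is $T^{\xi(q)}$ times the deck transformation $p\mapsto p-\alpha$ of $\Xt_q$.}
\end{equation}

\begin{prop}\label{prop:end}
For each polytope $P\subset\Int B$, the map $\rho_P$ extends to an isomorphism $\Gamma_0^P\cong H^*\End(\Pi_P)$.
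\end{prop}
\begin{proof}
The module $A(P)$ is free, so $\rho_P$ lifts to a map of complexes, which extends to the completion. It suffices to show that this map is invertible modulo some power of $T$.

Assume first that $P=\{q\}$. Choose $K$ meeting $X_q$ transversely in $m>0$ points, with a local system of rank $1$. Put $A=A(q)/T^\epsilon$ and $E=[\Xt_q,\Xt_q]_\epsilon$. Proposition \ref{prop:sheets} and Lemma \ref{lem:stalk} give an isomorphism of graded left $A$-modules
\begin{equation}
\bigoplus_{i=1}^mE[-d_i]\cong[K,\Xt_q]_\epsilon\cong\bigoplus_{i=1}^mA[-d_i-d].
\end{equation}
The second isomorphism follows from Equation \eqref{eq:deck}, and $d$ is the index of the intersection of a section with a fibre. After applying $\Hom_R(\fm,-)$, we may treat $A$ and $E$ as ordinary rings.

Comparing extreme degrees shows that $E$ is concentrated in a single degree, which is $0$ because $E$ has a unit. Since $E^m\cong A^m$, the $A$-module $E$ is projective of rank $1$. For a maximal ideal $\mathfrak p\subset A$, the unit does not lie in $\mathfrak pE$, since otherwise $E=\mathfrak pE$. The unit therefore generates $E$, and $A\to E$ is an isomorphism. This proves the proposition for points.

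In general, we apply Lemma \ref{lem:slice} to $A(P')/T^a\to[\Pi_P,\Pi_{P'}]_a$, for $P'\subseteq P$. The target has Mayer--Vietoris sequences by Proposition \ref{prop:MV}, and is continuous by Lemma \ref{lem:formula} and Corollary \ref{cor:small}. The source is clearly continuous. Finally, given a cut of $P'$ into $P_-$ and $P_+$ along $P_0$, convexity shows that a linear function $\alpha$ satisfies
\begin{equation}
\min_{P'}\alpha=\min\big(\min_{P_-}\alpha,\min_{P_+}\alpha\big),\qquad
\min_{P_0}\alpha=\max\big(\min_{P_-}\alpha,\min_{P_+}\alpha\big).
\end{equation}
This gives the short exact sequence for $A$, one power of $z$ at a time. It remains exact modulo $T^a$ because its terms are flat.

The extension to $\Gamma_0^P$ is multiplicative, since it is so modulo every power of $T$.
\end{proof}

\section{From local to global}\label{sec:global}

\subsection{Statement of the global results}\label{sec:mirror}

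Fix finitely many charts, with Lagrangian sections $s_k$ and caps $\Pi^k$ over boxes $B^k$. Choose compact sets $B_0^k\subset\Int B^k$ whose interiors cover $Q$. We only consider polytopes $P$ which are so small that $P$ lies in some $B_0^k$ and that, whenever $P\subset B_0^k\cap B_0^l$, there is a box $B'$ in the chart $l$ with
\begin{equation}\label{eq:fine}
P\subset\Int B'\subset B'\subset\Int B^k\cap\Int B^l .
\end{equation}

Let $\cG(P)$ be the following linear category. Its objects are the indices $k$ with $P\subset B_0^k$. The morphisms from $k$ to $l$ form a free $\Gamma^P$-module of rank $1$, generated by symbols $e^f$. Here $f$ is a function near $P$ with $s_l=s_k+df$, accompanied by an isomorphism of $\Pin$ structures. The relations are that $e^{f+\xi}=e^\xi e^f$ for integral affine $\xi$, and that changing the isomorphism of $\Pin$ structures changes the sign. Composition is given by $e^{f'}e^f=e^{f+f'}$.

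Choosing generators yields the \v Cech cocycle $\pm e^{f_{kl}+f_{lm}+f_{mk}}$. This is the gerbe $\beta$ of \cite{A17,A21}, up to the inversion which accompanies the choice of a covariant or a contravariant functor. Since $Y$ is smooth and quasi-compact, bounded coherent complexes are perfect. For a finite cover $\{P_i\}_{i\in I}$ of $Q$ by polytopes, we thus have
\begin{equation}\label{eq:Db}
D^b(Y,\beta)=\lim_{\emptyset\neq\sigma\subseteq I}\Perf\cG(P_\sigma),
\end{equation}
where empty intersections contribute the zero category. Refining the cover induces an equivalence. This follows from the theorem that $V\mapsto\Perf(\cO(V))$ satisfies descent for finite covers of an affinoid by affinoid subdomains \cite[Theorem 7.8]{Mat}.

Let $\cD(P)\subset\cC_\Lambda$ be the subcategory split-generated by $\Pi^k_P$. We shall see that it does not depend on $k$. Let $\cD\subset\cC_\Lambda$ consist of the objects $M$ such that $M_{P_i}\in\cD(P_i)$ for all members of some finite cover of $Q$ by polytopes.

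\begin{prop}\label{prop:descent}
There is a quasi-equivalence $\cD\simeq D^b(Y,\beta)$.
\end{prop}

\begin{prop}\label{prop:perfect}
Every object of $\cF(X)$ lies in $\cD$.
\end{prop}

\begin{prop}\label{prop:realise}
Let $S$ be a brane. Every object of $\cD$ is a summand of a pair $(K,b)$ whose terms are Hamiltonian images of $S$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The category $\cF(X)$ is a full subcategory of $\cC_\Lambda$, and $\cD$ is closed under summands. Branes exist by Lemma \ref{lem:adiabatic}. Propositions \ref{prop:perfect} and \ref{prop:realise} therefore show that $\cF(X)^\pi=\cD$, and give the second assertion. Proposition \ref{prop:descent} completes the proof.
\end{proof}

\subsection{Identifying the gerbe}

Write $\Xt^k_q$ for the plane $\Pi_{h_q}$ in the chart $k$, and $\kappa_q^k\co\Pi^k_q\to\Xt_q^k$ for the morphism induced by Equation \eqref{eq:kappa}. It is invertible in $\cC_\Lambda$ by Lemma \ref{lem:stalk}. A generator $e^f$ of $\cG(P)(k,l)$ determines an identification $\iota_f\co\Xt_q^k\to\Xt_q^l$, by $p\mapsto p-df(q)$.

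\begin{lem}\label{lem:gerbe}
There is a unique isomorphism $\theta_f\co\Pi^k_P\to\Pi^l_P$ in $\cC_\Lambda$ such that
\begin{equation}\label{eq:theta}
\kappa^l_q\circ\theta_f=T^{f(q)}\,\iota_f\circ\kappa_q^k\quad\text{for all $q\in P$.}
\end{equation}
These isomorphisms identify $\cG(P)$ with the full subcategory of $H^*\cC_\Lambda$ on the objects $\Pi^k_P$, compatibly with restriction.
\end{lem}
\begin{proof}
Take a box $B'$ as in Equation \eqref{eq:fine}, and a cap $\Pi'=\Pi_{h'}$ over it in the chart $l$. By stretching $h'$ we make its Hessian as small as we wish. Up to an integral affine change of coordinates, the passage to the chart $k$ is the shear $(x,p)\mapsto(x,p+df)$. If the Hessian is small, then $\Pi'$, and the linear paths from $\Pi'$ to $\Xt^l_q$ for $q\in P$, are also given by elements of $\cH$ in the chart $k$. The shear adds $f$ to Legendre transforms and preserves the Hamiltonians of paths. In particular it takes $h_q$ to $h_q-f(q)$.

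Since $B'\subset B^k\cap B^l$, Equation \eqref{eq:kappa} gives morphisms
\begin{equation}\label{eq:zigzag}
\Pi^k_P\to\Pi'_P\leftarrow\Pi^l_P .
\end{equation}
They commute with the morphisms to the fibres, computed in the charts $k$ and $l$ respectively. The two morphisms from $\Pi'$ to the fibre differ by $T^{f(q)}\iota_f$. By Lemma \ref{lem:stalk}, both arrows in Equation \eqref{eq:zigzag} thus become invertible in $\cC_\Lambda$ at each point of $P$.

After multiplying by a power of $T$, either arrow is defined in $\cC$. Its cone $N$ is small in $\cC^P$ by Corollary \ref{cor:small}. For $q\in P$, we have $T^\delta\id_{N_q}=0$ for some $\delta$. Now $[N,N_q]_{\delta+2}$ is the colimit of the groups $[N,N_{P'}]_{\delta+2}$ over neighbourhoods $P'$ of $q$ in $P$. Hence $T^{\delta+1}\id_{N_{P'}}$ is divisible by $T^{\delta+2}$ for some $P'$, and vanishes by Equation \eqref{eq:divisible}. Equation \eqref{eq:cech} shows that $N=0$ in $\cC_\Lambda$. So Equation \eqref{eq:zigzag} defines an isomorphism $\theta_f$, which satisfies Equation \eqref{eq:theta}.

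By Proposition \ref{prop:end}, the morphisms from $\Pi_P^k$ to $\Pi_P^l$ now form a free $\Gamma^P$-module of rank $1$, in degree $0$. As $\Gamma^P\to\Gamma^{\{q\}}$ is injective, identities between them may be checked at one point. Equations \eqref{eq:deck} and \eqref{eq:theta} then give uniqueness, linearity over $\Gamma^P$, and the relations $\theta_{f'}\theta_f=\theta_{f+f'}$ and $\theta_{f+\xi}=\rho_P(e^\xi)\theta_f$. The non-trivial automorphism of a $\Pin$ structure acts on Floer complexes by $-1$, which gives the last relation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:descent}]
The subcategories in Lemma \ref{lem:gerbe} have morphisms concentrated in degree $0$, so they are ordinary linear categories, and there are no higher coherences to check. The lemma therefore identifies the diagrams $P\mapsto\cD(P)$ and $P\mapsto\Perf\cG(P)$.

Fix a cover, and let $\cD_I$ consist of the objects $M$ with $M_{P_i}\in\cD(P_i)$ for all $i$. By Equation \eqref{eq:cech},
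\begin{equation}\label{eq:homs}
\Hom(M,N)\cong\lim_\sigma\Hom(M_{P_\sigma},N_{P_\sigma}),
\end{equation}
so $\cD_I\to\lim_\sigma\cD(P_\sigma)$ is fully faithful. An object $(M_\sigma)$ of the target is a finite diagram in $\cC_\Lambda$. Let $M$ be its limit. Then $M_{P_i}=\lim_\sigma M_{\sigma\cup\{i\}}=M_{\{i\}}$, since the cube $\sigma\mapsto M_{\sigma\cup\{i\}}$ is degenerate. Hence $\cD_I$ is equivalent to the limit in Equation \eqref{eq:Db}. These equivalences commute with refinement, so $\cD_I=\cD$.
\end{proof}

\subsection{Perfectness}

\begin{proof}[Proof of Proposition \ref{prop:perfect}]
Let $M=(K,b)$, with $b$ divisible by $T^a$. Fix $q\in\Int B_0^k$, and write $\Pi=\Pi^k$. It suffices to find a polytopal neighbourhood $P$ of $q$ with $M_P\in\cD(P)$.

For $N\in\cC$, let $\tau(N)$ be the infimum of the numbers $\eta$ such that, for some such $P$, the morphism $T^\eta\id_{N_P}$ factors through a finite iterated cone of shifts of $\Pi_P$. This factorisation means that the morphism vanishes in the Verdier quotient by these cones. Hence $\tau$ is subadditive in exact triangles. It changes by at most $\eta$ under an $\eta$-isomorphism near $q$.

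For any function $g$, the objects $\Pi(g)_P$ and $\Pi_P$ are $\eta$-isomorphic, with $\eta$ the oscillation of $g$ on $P$. Thus $\tau(\Pi(g))=0$. By Proposition \ref{prop:sheets}, $\tau(L/T^\epsilon)=0$ if $L$ is a brane transverse to $X_q$ and $\epsilon$ is small. Subadditivity gives $\tau(L/T^a)=0$, and Hamiltonian perturbation removes the transversality assumption. Since $M/T^a\cong K/T^a$, we conclude that $\tau(M/T^a)=0$. Choose $\eta<a$ and $P$ so that $T^\eta\id_{M_P/T^a}$ factors through a finite iterated cone of shifts of $\Pi_P$.

By Proposition \ref{prop:end}, $G=\Hom(\Pi_P,-)$ is a functor from $\cC^P$ to $\cC(\Gamma^P_0)$, and it has a left adjoint $F$ taking $\Gamma_0^P$ to $\Pi_P$. The cone $C(N)$ of the counit $FG(N)\to N$ is an exact functor which vanishes on $\Pi_P$. Hence $T^\eta$ annihilates $C(M_P)/T^a$, and by Equation \eqref{eq:divisible} it annihilates $C(M_P)$. Thus $M_P\cong FG(M_P)$ in $\cC_\Lambda$.

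After increasing $\eta$ slightly, multiplication by $T^\eta$ on $G(M_P)/T^a$ factors through a finite complex of free modules. We apply Lemma \ref{lem:perturb} with $\cB=\Gamma_0^P$. Over a ring concentrated in degree $0$, a pair as in Equation \eqref{eq:MC} is a finite complex of free modules. So $G(M_P)$ is a summand of such a complex after inverting $T$, and $M_P\in\cD(P)$.
\end{proof}

\subsection{Essential surjectivity}

\begin{proof}[Proof of Proposition \ref{prop:realise}]
Let $M\in\cD$. If $M$ is the image of an idempotent $e$ of an object of $\cC$, then $M\oplus M[1]$ is the cone of $1-e$. We may therefore assume that $M$ is an object of $\cC$.

Choose a cover with $M_{P_\sigma}\in\cD(P_\sigma)$ for all $\sigma$. Clearing denominators, we find $\delta_\sigma$ such that $T^{\delta_\sigma}\id_{M_{P_\sigma}}$ factors in $\cC$ through a finite iterated cone of shifts of some $\Pi^k_{P_\sigma}$. This cone is small in $\cC^{P_\sigma}$ by Corollary \ref{cor:small}. Put $\delta=1+\sum_\sigma\delta_\sigma$.

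Consider any filtered system $N_\lambda$ in $\cC$, any $a>0$, and the comparison map
\begin{equation}\label{eq:compare}
\colim_\lambda\big(\Hom(M,N_\lambda)/T^a\big)\to\Hom\big(M,\colim_\lambda N_\lambda\big)/T^a .
\end{equation}
Equation \eqref{eq:homs} holds in $\cC$, and localisation preserves colimits. The cone of the map \eqref{eq:compare} is therefore a finite limit of the corresponding cones for the objects $M_{P_\sigma}$. The cohomology of the cone indexed by $\sigma$ is annihilated by $T^{\delta_\sigma}$. Hence the cokernel of the map \eqref{eq:compare} on cohomology is annihilated by $T^\delta$. The constant $\delta$ depends neither on $a$ nor on the system.

Now choose $a>\delta$. By Corollary \ref{cor:generate}, $M/T^a$ is a filtered colimit of finite twisted complexes $N_\lambda$ of Hamiltonian images of $S$. Since $\Hom(M,N)/T^a$ is a shift of $\Hom(M/T^a,N)$, the morphism $T^\delta\id_{M/T^a}$ factors through some $N_\lambda$. Lemma \ref{lem:perturb} completes the proof.
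\end{proof}

\appendix

\section{Construction of the category}\label{sec:construction}

We prove Proposition \ref{prop:floer}. We use the directed category method of Abouzaid and Seidel, as presented in \cite{GPS}, with Hamiltonian terms cut off as in \cite{Amb}. Consistent choices of data, gluing, and signs are as in \cite{Sei}. For tautologically unobstructed Lagrangians, a category with the same Floer groups is constructed in \cite{AGV}.

\subsection{The directed category}

Put $\epsilon_i=2^{-i}$. The objects of an $A_\infty$ category $\cO$ are pairs $(K,i)$ of a brane and a positive integer. For $i<j$, choose a generic Hamiltonian $H^{ij}_{K,L}$ of $C^1$ norm at most $\epsilon_j/(100j)$, and set
\begin{equation}
\cO\big((K,i),(L,j)\big)=CF^*(K,L;H^{ij}_{K,L})\otimes R/T^i .
\end{equation}
The endomorphisms of $(K,i)$ are $R/T^i$ times a strict unit, and all other morphisms vanish.

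The operation $\mu^d$ on a sequence $(L_0,i_0),\dots,(L_d,i_d)$ counts rigid discs whose almost complex structure is $J^{i_m}_{L_m}$ along the boundary labelled $L_m$, and is generic in the interior. For $d\geq2$, the Hamiltonian term is obtained by cutting off the Hamiltonians $H^{ij}$ along the strip-like ends and gluing regions, and adding a small generic perturbation. A disc $u$ of topological energy $E(u)$ is given the weight $T^{E(u)+w}$, where
\begin{equation}
w=\sum_{0<m<d}\epsilon_{i_m}.
\end{equation}
The quantity $w$ is additive under gluing.

Each end or gluing region is labelled by a pair $l<m$, and contributes at most $2\|H^{i_li_m}\|$ to the curvature integral. These contributions add up to at most $\frac1{50}\sum_{m\geq1}\epsilon_{i_m}\leq w/25$. We choose the generic perturbations inductively so that the total remains below $w/2$. Then $E(u)+w$ bounds the geometric energy from above.

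Only discs with $E(u)+w<i_0$ are counted. By Definition \ref{def:brane}, no disc or sphere can bubble from these at the boundary. Since $c_1(X)$ vanishes on spheres, interior sphere bubbles are avoided in moduli spaces of dimension at most $1$ by genericity \cite{HS}. The $A_\infty$ relations therefore hold modulo $T^{i_0}$, as required.

\subsection{Planes and moving boundary conditions}

We also allow the last label $L_d$ to be a plane $\Pi$, taking the direct sum over all chords. This defines an $\cO$-module $(\Pi,j)$, once we know that the curves with given inputs and bounded energy form a compact family.

Lemma \ref{lem:adiabatic} excludes bubbling along the boundary labelled $\Pi$, since limits of lattice translates of $\Pi$ are again of the form $\Pi_h(f)$. This gives a gradient bound along that boundary, and so bounds the displacement of its lift to $\bR^n$ over the thick part of the domain. In the thin part, all but a bounded number of unit segments have small energy, and lie near a chord. The chords are uniformly separated, because the plane has finitely many local models. The lifted boundary thus stays within bounded distance of the input, and Gromov compactness applies as for a compact Lagrangian.

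Let $u_j\co(L,j)\to(L,j+1)$ be $T^{\epsilon_j}$ times the count of discs with one output, using the path $J^\nu_L$ for $\nu\in[j,j+1]$. More generally, a monotone isotopy from $L$ to $L'$ defines a module map $(L,j)\to(L',j+1)$. It is given by the same formulae as multiplication by $u_j$, with the puncture carrying $u_j$ replaced by a boundary interval along which the Lagrangian moves. This also defines $u_j$ for planes.

The moving boundary condition adds to $E(u)$ the boundary integral of the Hamiltonian, which is non-negative. The energy estimate therefore persists. So does the compactness argument, since the isotopy has bounded derivatives.

\subsection{Passing to the limit}

For a brane or plane $L$, let $\mathbf L$ be the mapping telescope of the maps $u_j$. Consider the dg category of $\cO$-modules. By Yoneda's lemma, for a brane $K$,
\begin{equation}\label{eq:holim}
\Hom(\mathbf K,\mathbf L)\simeq\operatorname*{holim}_i\operatorname*{hocolim}_j\ \cO\big((K,i),(L,j)\big).
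\end{equation}
This complex is derived complete. We define $\cA$ by taking the full subcategory on the modules $\mathbf K$, passing to a cofibrant resolution over $R$, and completing the morphism complexes. A plane defines the $\cA$-module $\Hom(-,\mathbf\Pi)$.

Multiplication by $u_j$ on either side is homotopic to a continuation map between Hamiltonians of size $O(\epsilon_j)$, multiplied by $T^{O(\epsilon_j)}$. Modulo $T^a$, and for indices larger than $a$, it is thus an $O(\epsilon_j)$-isomorphism. These errors are summable. It follows that the cohomology of Equation \eqref{eq:holim} modulo $T^a$ agrees, up to modules annihilated by $\fm$, with the colimit in (F1). The products agree because the extra weights tend to $0$. For transverse pairs, comparison with $H=0$ has errors tending to $0$ as well. This proves (F1).

The spaces of auxiliary data are contractible. Families of data with at most two parameters therefore extend the maps defined by monotone isotopies to the telescopes, and provide the homotopies required in (F2). For (F3), apply the flow of $-g\circ\pi$ to all the data. The usual change of variables transfers a moving boundary condition from one side of a strip to the other, preserving topological energy.

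Finally, suppose that all paths $J_L^\nu$ are constant. The truncations are then unnecessary, the maps $u_j$ become invertible over $\Lambda$, and $\cO\otimes\Lambda$ is a directed subcategory of the Fukaya category built as in \cite{Sei}. Restriction of Yoneda modules identifies that category with the corresponding full subcategory of $\cA\otimes\Lambda$. \qed

\end{document}
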